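\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ns}{\mathrm{ns}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{iprop}[ithm]{Proposition}
\newtheorem{icor}[ithm]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
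\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Heights on Cartan modular curves and exceptional primes of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an elliptic curve without complex multiplication over a number field of degree $d$ has absolutely reducible $p$-torsion for at most $C\log(2d)$ primes $p$, where $C$ is absolute and effective. This is optimal up to a factor $\log\log d$. We deduce an effective bound, depending only on the field, for the number of non-surjective primes $p\equiv1\bmod 4$. The main step is a height bound for algebraic points on non-split Cartan modular curves, obtained from a Thue--Siegel inequality anchored at a CM point.
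\end{abstract}

\maketitle

\section{Introduction}

Much of the work on quadratic Chabauty has been driven by Serre's uniformity question \cite{Serre}. Let $E$ be an elliptic curve over a number field $F$, without complex multiplication over $\Qbar$. A prime $p$ is \emph{exceptional} if the image of $G_F$ in $\GL(E[p])$ does not contain $\SL_2(\F_p)$. Serre proved that there are finitely many exceptional primes, and asked whether they can be bounded independently of $E$. The hardest case is that of non-split Cartan subgroups and their normalisers, where Mazur's method has no rank zero quotient of the Jacobian of $X_\ns^+(p)$ to work with.

Quadratic Chabauty uses instead the $p$-adic heights attached to correspondences. Their local components at bad primes can now be computed, by work of Betts, Duque-Rosero, Hashimoto and Spelier for hyperelliptic curves \cite{BDHS} and of Balakrishnan, M\"uller and Vonk for $X_\ns^+(p)$ \cite{BMV}. The set $X_\ns^+(p)(\Q)$ is now known for $13\le p\le31$; see \cite{BDMTV,BMV}. However, such computations treat one curve over one field at a time.

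In this paper we use the real-valued versions of these heights to treat all levels and all number fields at once.

\begin{ithm}[cf.\ \S\ref{ss:proofs}]\label{thm:A}
There is an effective absolute constant $C$ with the following property. If $E$ is a non-CM elliptic curve over a number field of degree $d$, then $E[p]$ is absolutely reducible for at most $C\log(2d)$ primes $p$.
\end{ithm}

For odd $p$, absolute reducibility means that the image lies in a Borel or a non-split Cartan subgroup. A fixed curve over $\Q$ acquires isogenies for each of the first $k$ primes over a field of degree $\exp(O(k\log k))$. So the bound is optimal up to a factor $\log\log d$. Let $r(F)$ denote the $2$-rank of the class group of $F$.

\begin{ithm}[cf.\ \S\ref{ss:proofs}]\label{thm:B}
There is an effective absolute constant $C$ with the following property. A non-CM elliptic curve $E$ over a number field $F$ of degree $d$ has at most $(2d)^C+Cr(F)$ exceptional primes $p\equiv1\bmod4$. In all, it has at most $(2d)^C+C(r(F)+m)$ exceptional primes, where $m$ is the number of places $v\nmid6$ at which $E$ has Kodaira type $\mathrm{III}$ or $\mathrm{III}^*$.
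\end{ithm}

\begin{icor}
If $N$ has $k$ distinct prime factors, then every point of $X_\ns(N)$ of degree less than $\frac12e^{k/C}$ is a cusp or a CM point. If more than $(2d)^C+Cr(F)$ of these factors are $1$ modulo $4$, then the same holds for every point of $X_\ns^+(N)(F)$.
\end{icor}

Isogeny estimates bound the exceptional primes in terms of $d$ and the height of $E$ \cite{MW,LeFourn}. Over $\Q$, the Borel and split Cartan cases of Serre's question were settled by Mazur and by Bilu and Parent \cite{BP}. Very recently, \c{T}urca\c{s} \cite{Turcas} showed that the weak Bombieri--Lang conjecture implies a bound $P(d)$ on the exceptional primes in degree $d$. It is reported in \cite[\S1]{BMV} that OpenAI has announced a proof of the Bombieri--Lang conjecture, and that Alp\"oge and a collaborator have announced a positive answer to Serre's question over $\Q$. We use none of these results. For fixed $d$ they give a stronger qualitative conclusion than ours, since they bound the size of the primes, whereas we bound only their number. But the Bombieri--Lang conjecture supplies neither an effective constant nor a rate of growth in $d$, and these are the content of Theorems~\ref{thm:A} and~\ref{thm:B}.

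\smallskip
As in \cite{BP}, we play an upper bound for heights against an isogeny estimate. The upper bound needed in the Cartan case has the form $h\le N^C$, for points of degree $d$ on $X_\ns(N)$, where $N$ has $k\gg\log(2d)$ prime factors (Theorem~\ref{thm:cartan}). There are three difficulties.

The first is that Vojta's proof of the Mordell conjecture \cite{Vojta91} compares two points of large height, and so is ineffective. We replace one of the two points by a CM point. Its height is too small for the usual argument, but only by a bounded factor, and we recover this factor from the $2^k$ automorphisms of $X_\ns(N)$. The idea of a known anchor, and of gaining from a group action, comes from Bombieri's Thue--Siegel principle \cite{Bom82,Bom93}. Automorphisms are used in a different way, through Mumford's inequality, in \cite{GFP}. Our inequality is Theorem~\ref{thm:TS}.

The second difficulty is that this gain does not grow with the size of the primes dividing $N$, so the arithmetic quantities involved must be known up to bounded factors. In particular we need the following estimate, which comes from the local heights at the primes of bad reduction. Compare \cite{MU} for Heegner points on $X_0(N)$.

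\begin{iprop}[cf.\ Proposition~\ref{prop:anchor}]
Let $N$ be a product of $k\ge2$ distinct primes, each at least $Ck$, and let $Y$ be the modular curve attached to the Cartan subgroup $(\Z[i]/N)^\times$. Then the tautological point of $Y$ with $j=1728$ has N\'eron--Tate height $\gg2^{-k}\log N$ in each eigenspace of the $2^k$ natural automorphisms.
\end{iprop}

The third difficulty is that we have no control of Mordell--Weil ranks over a general field $F$. We therefore take traces down to $\Q(i)$, where Kolyvagin's method shows that the factors which see the CM point have rank one over their Hecke fields. Factors of this kind also underlie \cite{DLF}. We must then show that the trace of a large point stays large in these particular factors.

\begin{ithm}[cf.\ Theorem~\ref{thm:orthogonal}]
Let $X$ be a modular curve of odd level $N$ and degree $n$ over the $j$-line. Let $x,x'\in X(\Qbar)$ be non-isogenous points with the same $j$-height $h\ge N^C$. Then $|\langle x,sx'\rangle|\ll\|s\|h/n$ for every $\Q$-endomorphism $s$ of the Jacobian, where $\|s\|$ is the Hilbert--Schmidt norm.
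\end{ithm}

This estimate also handles the Borel case. The closest earlier result here is Parent's polynomial height bound for quadratic points on $X_0(p)$, which assumes a conjecture of Brumer \cite{Parent}.

The method needs many automorphisms, and so it says nothing about $X_\ns^+(p)(\Q)$ for a single prime $p$. We have also not been able to remove the term $m$ from Theorem~\ref{thm:B}; see Remark~\ref{rem:limit}.

\smallskip
Section~\ref{sec:heights} sets up height inequalities on products of modular curves, and Section~\ref{sec:TS} proves the Thue--Siegel inequality. Section~\ref{sec:traces} studies traces of large points. Section~\ref{sec:cartan} contains the estimates specific to Cartan curves. The theorems above are deduced in Section~\ref{sec:applications}.

Throughout, $C$ denotes an effective absolute constant which may change from line to line. In a hypothesis it is understood to be sufficiently large. Implied constants are effective and absolute.

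\section{Heights on products of modular curves}\label{sec:heights}

A \emph{modular curve of level $N\ge2$} will mean a compactified curve $X=X_H$, where $H\subset\GL_2(\Z/N)$ contains the scalars and has surjective determinant. It is geometrically connected over $\Q$. We write $J_X$ for its Jacobian, $g_X$ for its genus and $n_X$ for the degree of $j\colon X\to\mathbb P^1$. Thus $g_X\le n_X\le N^3$. For a non-cuspidal point $x$, let $h(x)$ be the maximum of $1$ and the absolute logarithmic height of $j(x)$.

By the Manin--Drinfeld theorem, the class of $x-(\text{cusp})$ in $J_X(\Qbar)\otimes\R$ does not depend on the cusp. We denote it by $x$ again. The N\'eron--Tate pairing $\langle\ ,\ \rangle$ is normalised so that $|x|^2=\langle x,x\rangle$ is the canonical height attached to the theta divisor.

Homomorphisms of Jacobians are always defined over $\Q$, and may have real coefficients. We write $t'$ for the adjoint of $t$, $\tr$ for the trace on the Lie algebra, and $\|t\|^2=\tr(t't)$.

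\subsection{Line bundles}

Let $X$ and $Y$ be modular curves of level $N$. We use adelically metrised $\Q$-line bundles \cite{Zhang}, written additively. The bundles we need are the following, where $t\colon J_X\to J_Y$ and $s\colon J_Y\to J_Y$ have rational coefficients.
\begin{itemize}
\item $\xi_X=\frac1{n_X}j^*\mathcal O(1)$, with the Weil metric. It is nef, of degree $1$ and self-intersection $0$.
\item $\cP_t$ is the pullback to $Y\times X$ of the Poincar\'e bundle with its canonical metric, normalised to have height function $2\langle y,tx\rangle$.
\item $\Theta_s$ is half the restriction of $\cP_s$ to the diagonal of $Y\times Y$. It has degree $\tr s$ and height function $\langle y,sy\rangle$. We write $\Theta_Y$ when $s=1$.
\end{itemize}
We do not distinguish a bundle on a factor from its pullback to $Y\times X$. A combination of the $\cP$'s and $\Theta$'s is nef if the corresponding quadratic form on $J_Y\times J_X$ is positive semidefinite. On $Y\times X$, a product of two bundles is a geometric intersection number and a product of three is an arithmetic one. The arithmetic intersection number on $Y$ is written $(\ \cdot\ )_Y$.

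We have
\begin{equation}\label{eq:square}
(a\xi_Y+b\xi_X-\cP_t)^2=2ab-2\|t\|^2 .
\end{equation}
Every curve in $Y\times X$ defined over $\Q$ is numerically of this form, with $t$ the homomorphism it induces. For a bundle $A$ on $Y$ we have
\begin{equation}\label{eq:deligne}
A\cdot\cP_t^2=-2(A\cdot\Theta_{tt'})_Y .
\end{equation}
Indeed, the Deligne pairing of the Poincar\'e bundle on $J_X\times X$ with itself is a metrised bundle on $J_X$ on which $[2]^*$ acts as $4$. By the Faltings--Hriljac formula its height function is $-2|\cdot|^2$. So it is $-2$ times the canonically metrised theta bundle.

\subsection{Discs}

\begin{lemma}\label{lem:discs}
Let $x\in X(\Qbar)$ be non-cuspidal. There are a formal map $\varphi_x\colon\operatorname{Spf}\Qbar[\![z]\!]\to X$ centred at $x$, with ramification index at most $3$, and radii $r_v$ indexed by the places of a field of definition, almost all equal to $1$, such that:
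\begin{enumerate}[(a)]
\item if $v$ is finite, then $\varphi_x$ converges on $|z|<r_v$, and $\log^+|j|$ is constant there;
\item if $v$ is infinite, then $\varphi_x$ converges on $|z|<2r_v$ and lifts to the upper half-plane $\HH$, and $\log^+|j|$ varies by $O(1)$ on $|z|\le r_v$;
\item the normalised sum $\kappa(x)=-\sum_v\log r_v$ satisfies $0\le\kappa(x)\ll h(x)+\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a Legendre parameter for $j(x)$. Trivialise the $N$-torsion of the Legendre curve with parameter $\lambda+z$ over $\Qbar[\![z]\!]$, compatibly with $x$. This defines $\varphi_x$. Put $m_v=\min(|\lambda|_v,|1-\lambda|_v)$. Take $r_v=m_v/2$ at the infinite places and $r_v=|2N|_v^Cm_v$ at the finite places. Then (c) follows from $h(\lambda)\ll h(x)$. Part (b) follows from the estimate $\log^+|j|=2\log\max(|\lambda|,|\lambda|^{-1},|1-\lambda|^{-1})+O(1)$.

For (a), suppose first that $|j(x)|_v>1$. On our disc, $j$ and hence the Tate parameter $q$ change by a factor within $|N|_v^2$ of $1$. So $q^{1/N}$ is analytic there, and it uniformises $X$ near the cusps.

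Now suppose that $|j(x)|_v\le1$. Then $|2|_v^4\le|\lambda|_v,|1-\lambda|_v\le|2|_v^{-4}$. So there is a change of variables to a model with good reduction, over the valuation ring $\mathcal O$ of $\C_v$, which together with its inverse has coefficients bounded by a fixed power of $|2|_v^{-1}$. Applying it to the whole family gives an elliptic curve over $\mathcal O[\![z/2^C]\!]$. Multiplication by $N$ has derivative $N$ along the fibres. By Hensel's lemma, every $N$-torsion point therefore extends over the disc $|z|<|2^CN^2|_v$.
\end{proof}

\begin{lemma}\label{lem:curvature}
Suppose that $\|s\|,\|t\|\le1$.
\begin{enumerate}[(a)]
\item Let $v$ be finite, and let $\varphi,\varphi'$ be analytic maps from open discs to $Y,X$ over $\C_v$. On any closed subpolydisc, every frame of $(\varphi\times\varphi')^*\cP_t$ or of $\varphi^*\Theta_s$ has constant norm.
\item We have $(\xi_Y\cdot\Theta_s)_Y=\frac1{n_Y}\int_{Y(\C)}\log^+|j|\,c_1(\Theta_s)$.
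\item On $Y(\C)$, the form $c_1(\Theta_s)$ is bounded by $N^C$ times the hyperbolic area form.
\item The bundles $\xi_Y,\xi_X,\Theta_X,\Theta_s,\cP_t$ are differences of nef bundles whose triple intersection numbers with one another are at most $N^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On each horizontal or vertical slice, $\cP_t$ has zero curvature. The logarithm of the norm of a frame is thus harmonic on a disc, and so is constant on each slice. For $\Theta_s$, restrict to the diagonal.

(b) Use the section of $n_Y\xi_Y$ with divisor $j^*\infty$. The cusps have N\'eron--Tate height zero. At a finite place, the region $|j|>1$ is covered by Tate discs, so $c_1(\Theta_s)$ vanishes there by (a). Only the archimedean term remains.

(c) Let $\phi$ be a weight $2$ cusp form on $\Gamma(N)$ of $L^2$-norm $1$. The mean value inequality gives $|\phi|\ll1$ for $\operatorname{Im}\tau\ge\sqrt3/2$. The Schwarz lemma in $q^{1/N}$ improves this to $|\phi(\tau)|\ll e^{-2\pi\operatorname{Im}\tau/N}$. So on each translate of the standard fundamental domain, $c_1(\Theta_Y)$ is at most $N^C(\operatorname{Im}\tau)^2e^{-4\pi\operatorname{Im}\tau/N}$ times the area form. Finally $\pm c_1(\Theta_s)\le c_1(\Theta_Y)$.

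(d) By (b) and the last estimate, $(\xi_Y\cdot\Theta_Y)_Y\le N^C$. The Hodge index theorem for $\Theta_Y-g_Y\xi_Y$ gives $(\Theta_Y\cdot\Theta_Y)_Y\le N^C$. Hence $W=\xi_Y+\xi_X+\Theta_Y+\Theta_X$ has $W^3\le N^C$. For each bundle $L$ in the list, $W\pm L$ is nef, and the claim follows.
\end{proof}

\subsection{Small sections}

For the rest of this section, let
\[
L=a\xi_Y+b\xi_X+\Theta_s-\cP_t .
\]
Let $M$ be a sufficiently divisible positive integer. We say that $\sigma\in H^0(Y\times X,ML)$ has \emph{size at most $\eta$} if its supremum norm is at most $1$ at every finite place and at most $e^{M\eta}$ at infinity.

\begin{proposition}\label{prop:cauchy}
Let $P=(y,x)$ have non-cuspidal coordinates, and let $\sigma\ne0$ have size at most $\eta$. Let $(i_1,i_2)$ be a vertex of the Newton polygon of $\sigma$ at $P$, with respect to local coordinates on $Y$ and $X$. Then
\[
h_L(P)+\eta+\frac{3i_1}M\kappa(y)+\frac{3i_2}M\kappa(x)\ge-C\Bigl(\frac{|a|}{n_Y}+\frac{|b|}{n_X}\Bigr)-N^C\|s\| .
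\]
\end{proposition}

\begin{proof}
After pulling back along $\varphi_y\times\varphi_x$ we get a vertex $(k_1,k_2)$ with $k_1\le3i_1$ and $k_2\le3i_2$. Its coefficient is a non-zero element $c$ of the fibre of $ML$ at $P$, and $Mh_L(P)=-\sum_v\log\|c\|_v$. Let $r_v,r_v'$ be the radii attached to $y,x$.

At a finite place, $L$ has frames of constant norm on all smaller closed bidiscs, by Lemmas~\ref{lem:discs}(a) and~\ref{lem:curvature}(a). Cauchy's inequality gives $\|c\|_v\,r_v^{k_1}r_v'^{\,k_2}\le1$.

At an infinite place, write $\sigma=\phi e$ for a frame $e$. The mean of $\log|\phi|$ over a torus is a convex function of the logarithms of its radii $r,r'$. On a non-empty open set it equals $\log|c/e(P)|+k_1\log r+k_2\log r'$, because $(k_1,k_2)$ is a vertex. It is therefore at least this affine function everywhere. It remains to compare $\log\|e(P)\|$ with the mean of $\log\|e\|$ over the torus of radii $r_v,r'_v$. The bundles $\xi$ contribute $O(|a|/n_Y+|b|/n_X)$, by Lemma~\ref{lem:discs}(b). The bundle $\cP_t$ contributes nothing, since its potential is harmonic in each variable. The bundle $\Theta_s$ contributes at most $N^C\|s\|$, by Lemma~\ref{lem:curvature}(c) and the Schwarz--Pick lemma. Now sum over all places.
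\end{proof}

Small sections come from Yuan's inequality \cite[Theorem~2.2]{Yuan}, which extends to nef adelic bundles by uniform approximation. Combined with Minkowski's second theorem, it says the following. If $L=A-B$ with $A$ and $B$ nef, then $H^0(Y\times X,ML)$ has a basis of sections of sizes at most $\eta_1,\dots,\eta_R$, where
\begin{equation}\label{eq:yuan}
\eta_1+\dots+\eta_R\le-\tfrac16(A^3-3A^2B)M^2+o(M^2)\qquad(M\to\infty).
\end{equation}

\begin{proposition}\label{prop:lower}
Let $P=(y,x)$ have non-cuspidal coordinates. Let $0<\delta\le1$, and let $Q\ge N$ be an upper bound for $|a|,|b|,\|s\|,\|t\|$. Suppose that $L-\delta(\xi_Y+\xi_X)$ is numerically the sum of a nef class and an effective $\Q$-divisor not passing through $P$. Then
\[
h_L(P)\ge-C\delta\bigl(h(y)+h(x)\bigr)-(Q/\delta)^C .
\]
\end{proposition}

\begin{proof}
The Seshadri constant of $\xi_Y+\xi_X$ at $P$ is at least $1$. So for large $M$ the sections of $ML$ surject onto the jets of order less than $\delta M/2$ at $P$ \cite[Theorem~5.1.17]{Laz}. This jet space has dimension at least $\delta^2M^2/8$.

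Take a basis as in \eqref{eq:yuan}. We have $R\le Q^CM^2$, and $\sum\eta_i\le Q^CM^2$ by Lemma~\ref{lem:curvature}(d). Each $\eta_i$ is at least $-Q^C$, because an effective arithmetic divisor meets $(\xi_Y+\xi_X)^2$ non-negatively. So fewer than $\delta^2M^2/8$ of the $\eta_i$ exceed $(Q/\delta)^C$. Hence some section of size at most $(Q/\delta)^C$ vanishes to order less than $\delta M/2$ at $P$. Apply Proposition~\ref{prop:cauchy} to it.
\end{proof}

The next statement is a quantitative form of the estimate behind the method of Manin and Dem'janenko.

\begin{corollary}\label{cor:equi}
For a non-cuspidal point $y$, a real endomorphism $s$ of $J_Y$ and $0<\delta\le1$,
\[
\bigl|\langle y,sy\rangle-\tr(s)h(y)/n_Y\bigr|\le\|s\|\bigl(C\delta h(y)+(N/\delta)^C\bigr).
\]
\end{corollary}

\begin{proof}
We may assume that $s$ and $\delta$ are rational and that $\|s\|\le1$. Apply Proposition~\ref{prop:lower} with $X=Y$, $P=(y,y)$ and $L=\delta(\xi_Y+\xi_X)\pm(\Theta_s-\tr(s)\xi_Y)$.
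\end{proof}

\section{A Thue--Siegel inequality}\label{sec:TS}

\subsection{Dyson's lemma}

Fix weights $u,v>0$. The \emph{index} $\ind_P(D)$ of an effective divisor $D$ at $P\in Y\times X$ is the minimum of $i_1/u+i_2/v$ over the monomials of a local equation. It is additive in $D$. We have the weighted B\'ezout inequality
\begin{equation}\label{eq:bezout}
(D\cdot D')_P\ge uv\,\ind_P(D)\ind_P(D') .
\end{equation}
For rational $u/v$ this follows from the unweighted case by extracting roots of the coordinates, and the general case follows by continuity. The next lemma is a form of Vojta's version of Dyson's lemma \cite{Vojta89}. We include the short proof.

\begin{lemma}\label{lem:dyson}
Let $D$ be an effective $\Q$-divisor on $Y\times X$, with $D\cdot\xi_X=a\ge2u$ and $D\cdot\xi_Y=b\ge2v$. Let $P_i=(y_i,x_i)$, for $1\le i\le m$, be points with the $y_i$ distinct and the $x_i$ distinct. If $D$ has index at least $1$ at every $P_i$, then
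\[
muv\le D^2+(2g_Y+m)b^2 .
\]
\end{lemma}

\begin{proof}
Let $Z$ be an irreducible curve which is not a fibre of either projection, and let $b_Z\ge1$ be its degree over $Y$. Differentiating local equations in the $Y$-direction gives a non-zero section of $(\mathcal O(Z)\otimes\Omega_Y)|_Z$. So
\begin{equation}\label{eq:tangency}
Z^2+(2g_Y-2)b_Z\ge0 .
\end{equation}
Put $\iota_i=\ind_{P_i}(Z)$. The derivative has index at least $\iota_i-1/u$. By \eqref{eq:bezout}, the left side of \eqref{eq:tangency} is therefore at least $\sum_i(uv\iota_i^2-v\iota_i)$. Restricting to $\{y_i\}\times X$ shows that $v\iota_i\le b_Z$. Hence $uv\sum\iota_i^2\le Z^2+(2g_Y+m)b_Z$.

Write $D=D_0+\sum_y\mu_y(\{y\}\times X)+\sum_x\nu_x(Y\times\{x\})$, where $D_0=\sum e_ZZ$ contains no fibres. Apply \eqref{eq:bezout} to pairs of distinct components, and use $\sum e_Z^2b_Z\le b^2$. This gives
\[
uv\sum_i\ind_{P_i}(D_0)^2\le D_0^2+(2g_Y+m)b^2 .
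\]
Let $\mu=\sum\mu_y\le a$ and $\nu=\sum\nu_x\le b$. Then $D_0^2=D^2-2\mu b-2\nu a+2\mu\nu\le D^2-\mu b-\nu a$. On the other hand $\ind_{P_i}(D_0)\ge1-\mu_{y_i}/u-\nu_{x_i}/v$, so
\[
uv\,\ind_{P_i}(D_0)^2\ge uv-2v\mu_{y_i}-2u\nu_{x_i}\ge uv-b\mu_{y_i}-a\nu_{x_i}.
\]
Summing over $i$ gives the result.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{thm:TS}
Let $X,Y$ be modular curves of level $N$, with $n=n_X$ and $n/2\le n_Y\le2n$. Let $t\colon J_X\to J_Y$ have rational coefficients, and suppose that
\[
1\le\|t\|^2\le2,\qquad(\xi_Y\cdot\Theta_{tt'})_Y\le\Lambda\,\frac{\log N}n
\]
for some $\Lambda\ge1$. Let $y_1,\dots,y_m\in Y(\Qbar)$ be distinct points with $j=1728$. Let $x_1,\dots,x_m\in X(\Qbar)$ be distinct non-cuspidal points with $h(x_i)=h$. Suppose that, for some $0<\gamma\le1$ and all $i$,
\[
\langle y_i,tx_i\rangle\ge\beta:=\sqrt{\gamma h\log N/n}.
\]
If $m\gamma^2\ge C\Lambda$, then $h\le N^C$.
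\end{theorem}

\begin{proof}
Suppose that $h$ exceeds a large power of $N$. Choose an absolute $C_1\ge1$ with $\kappa(y_i)\le C_1\log N$ and $\kappa(x_i)\le C_1h$. Put $\tau=\|t\|^2$ and
\[
u=\frac\beta{24C_1\log N},\qquad v=\frac\beta{24C_1h},\qquad b=\frac{\beta n}{4h},\qquad a=\frac{\tau+muv/4}b .
\]
Since $m\le n$, we have $\gamma\ge n^{-1/2}$ and $muv=m\gamma/(576C_1^2n)\le1$. It follows that
\begin{equation}\label{eq:sizes}
a\asymp\frac1b\asymp\frac\beta{\gamma\log N}=\sqrt{\frac h{\gamma n\log N}} .
\end{equation}
In particular $a$ exceeds a large power of $N$. Also $a>2u$ and $b>2v$. All the inequalities below have room to spare, so we may perturb the parameters to make $\sqrt a$ and $b$ rational.

\emph{A small section.} Let
\[
L_Y=(a-\tau\sqrt a)\xi_Y+\sqrt a\,\Theta_{tt'},\qquad L=L_Y+b\xi_X-\cP_t,\qquad B=\Theta_X/\sqrt a .
\]
The bundle $L_Y$ is nef of degree $a$, so $L^2=muv/2$ by \eqref{eq:square}. The bundle $A=L+B$ is nef, because the form $\sqrt a\,|t'y|^2-2\langle t'y,x\rangle+|x|^2/\sqrt a$ is positive semidefinite. As $B^3=0$, we have $A^3-3A^2B=L^3-3LB^2$.

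We expand this using $L_Y^3=L_Y^2\cP_t=0$, the inequality $L_Y^2\xi_X\ge0$, and \eqref{eq:deligne}. By Lemma~\ref{lem:curvature}(d) and \eqref{eq:sizes}, all the other terms are $O(N^C)$. We obtain
\[
A^3-3A^2B\ge-6(L_Y\cdot\Theta_{tt'})_Y-N^C\ge-6a\Lambda\frac{\log N}n-N^C\sqrt a\ge-7a\Lambda\frac{\log N}n .
\]
By Riemann--Roch, $R\ge(\frac12L^2+o(1))M^2$. So for large $M$, \eqref{eq:yuan} gives a non-zero section $\sigma$ of $ML$ of size at most $\eta$, where
\[
\eta\ll\frac{a\Lambda\log N}{n\,muv}\ll\frac{\Lambda}{m\gamma^2}\,\beta .
\]
By hypothesis, we may take $\eta=\beta/8$.

\emph{Non-vanishing.} We have $(2g_Y+m)b^2\ll n/a^2$, which is less than $muv/2$. By Lemma~\ref{lem:dyson}, the divisor $\frac1M\operatorname{div}\sigma$ has index less than $1$ at some $P=(y_i,x_i)$. So the Newton polygon of $\sigma$ at $P$ has a vertex with $i_1/u+i_2/v<M$. For this vertex,
\[
\frac{3i_1}M\kappa(y_i)+\frac{3i_2}M\kappa(x_i)\le\beta/8 .
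\]

\emph{Conclusion.} Proposition~\ref{prop:cauchy} now gives $h_L(P)\ge-\beta/4-Ca/n-N^C\sqrt a$. On the other hand, $|t'y_i|^2\le N^C$ by Corollary~\ref{cor:equi}, and $bh/n=\beta/4$. So
\[
h_L(P)\le\beta/4-2\beta+Ca/n+N^C\sqrt a .
\]
By \eqref{eq:sizes}, we have $a/n\ll\beta/(\gamma n)\le\beta/(m\gamma^2)$ and $\sqrt a\ll\beta\sqrt{n/a}$. The error terms are therefore small multiples of $\beta$, and the two inequalities contradict each other.
\end{proof}

\section{Traces of large points}\label{sec:traces}

In this section $X$ is a modular curve of odd level $N$, and $n=n_X$. We write $\xi_1,\xi_2$ for the two pullbacks of $\xi_X$ to $X\times X$. The \emph{total degree} of a curve $Z\subset X\times X$ is $Z\cdot(\xi_1+\xi_2)$.

\subsection{Correspondences of small degree}

A \emph{modular correspondence} is the closure of the image in $X\times X$ of the graph of an element of $\GL_2^+(\Q)$ acting on $\HH$. It joins only isogenous points, and a pair of non-CM points lies on at most one modular correspondence. The next lemma adapts an argument that is familiar for automorphisms; see \cite{DLM}, and compare \cite{CU}.

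\begin{lemma}\label{lem:rigid}
Let $Z\subset X\times X$ be a curve, irreducible over $\Q$, with no fibre among its geometric components. Let $\delta$ be its total degree. If $\delta<n/1000$, then $Z$ is a union of modular correspondences. If $\delta\ge n/1000$, then $Z^2\ge-2000\delta^2$.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{eq:tangency} and $g_X\le n$. Suppose that $\delta<n/1000$. By the Eichler--Shimura relation at $2$, the endomorphism of $J_X$ induced by $Z$ commutes with $T_2$. So for all points $x,x'$,
\[
Z(T_2x)+T_2(Zx')\sim T_2(Zx)+Z(T_2x') .
\]
These divisors have degree at most $6\delta$, while the gonality of $X$ is at least $7n/800$ \cite{Abr}. They are therefore equal. Taking $x'$ general, we get $Z\circ T_2=T_2\circ Z$ as correspondences.

A finite $T_2$-stable set consists of cusps, since an elliptic curve is $2$-power isogenous to infinitely many others. The set of $x$ for which $Zx$ contains a cusp is finite and $T_2$-stable. The same holds for the transpose of $Z$. So $Z$ joins cusps only to cusps.

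Let $\widetilde Z$ be the preimage of $Z$ in $\HH\times\HH$. Consider the points of $\HH$ above which some branch of $\widetilde Z$ ramifies under the first projection. Their image $S$ in $X$ is finite. The preimage of $Z\circ T_2$ is a union of translates of $\widetilde Z$ in the first variable, and that of $T_2\circ Z$ is a union of translates in the second. So $S$ is $T_2$-stable, and hence empty. The normalisation of $\widetilde Z$ is thus a covering space of $\HH$, under either projection. Each component is then the graph of an automorphism of $\HH$. This automorphism commensurates $\SL_2(\Z)$, so it comes from $\GL_2^+(\Q)$.
\end{proof}

\begin{theorem}\label{thm:orthogonal}
Let $x,x'\in X(\Qbar)$ be non-cuspidal, with $h(x)=h(x')=h\ge N^C$. Suppose that $(x,x')$ lies on no modular correspondence of total degree less than $n/1000$. Then $|\langle x,sx'\rangle|\ll\|s\|h/n$ for every real endomorphism $s$ of $J_X$.
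\end{theorem}

\begin{proof}
We may assume that $s$ is rational and $\|s\|\le1$. By \eqref{eq:square}, the bundle $L_0=2(\xi_1+\xi_2)-\cP_s$ is big. So it is the class of an effective $\Q$-divisor $D_1+D_2$ over $\Q$. Here $D_1$ collects the $\Q$-irreducible components of total degree less than $n/1000$ which are not unions of fibres. By Lemma~\ref{lem:rigid}, $D_1$ does not pass through $(x,x')$.

Let $Z$ be a component of $D_2$, with coefficient $e$ and total degree $\delta$. Then $e\delta\le4$, so $D_2\cdot Z\ge eZ^2\ge-8000\delta$. Hence $D_2+8000(\xi_1+\xi_2)$ is nef. Apply Proposition~\ref{prop:lower} to $L_0+8001(\xi_1+\xi_2)$, with parameter $1/n$. This gives $\langle x,sx'\rangle\le Ch/n$. The same argument applies to $-s$.
\end{proof}

\subsection{Central points}\label{ss:central}

Conjugates of a point may be isogenous to one another, and may then cancel in the trace. We control this by moving to the centre of the isogeny class, following Elkies \cite{Elkies}.

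Let $E/F$ be a non-CM elliptic curve, let $d=[F:\Q]$, and fix a subfield $K\subset F$. Let $\cG\subset G_K$ be the stabiliser of the $\Qbar$-isogeny class of $E$. It contains $G_F$. Choosing isogenies $E^\sigma\to E$ gives homomorphisms $\cG\to\PGL(V_\ell E)$ extending the action of $G_F$. So $\cG$ acts on the tree of homothety classes of lattices in $V_\ell E$. Let $\delta_\ell\colon\cG\to\{\pm1\}$ record the parity of the valuation of the determinant. It is trivial on $G_F$. If $\delta_\ell=1$, the compact group $\cG$ fixes a vertex. Otherwise it stabilises an edge, whose ends it permutes through $\delta_\ell$.

Let $p$ be an odd prime with $E[p]$ absolutely reducible. We call $p$ a \emph{Borel prime} if $E[p]$ is reducible, and a \emph{Cartan prime} otherwise. A \emph{Borel structure} is an oriented edge of the tree at $p$. A \emph{Cartan structure} is a vertex $[\lambda]$ together with an embedding $\F_{p^2}\to\End(\lambda/p\lambda)$. Let $w_p$ be the involution that reverses an edge or conjugates an embedding. Let $R_p$ be the correspondence of degree $p$ that joins an oriented edge to the others with the same origin.

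\begin{definition}\label{def:regular}
A Borel or Cartan prime $p$ is \emph{regular} if:
\begin{enumerate}[(i)]
\item there is a $G_F$-fixed structure $x_p$ of the corresponding type whose $\cG$-orbit is either a single point or a pair joined by $w_p$ or $R_p$;
\item $\delta_p$ lies in the group generated by the $\delta_\ell$ with $\ell\ne p$.
\end{enumerate}
\end{definition}

We will use the following consequence of \cite[\S1]{Serre}:
\begin{equation}\label{eq:inertia}
\text{at a place above $p$, the image of inertia in $\PGL(E[p])$ has an element of order $\gg p/d$.}
\end{equation}

\begin{lemma}\label{lem:regular}
Condition (ii) fails for at most $\log_2d$ primes. Condition (i) fails for $O(\log 2d)$ primes, all of which are $O(d^3)$.
\end{lemma}

\begin{proof}
The $\delta_\ell$ generate a group of order at most $d$, and those for which (ii) fails are independent. This proves the first claim.

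Let $F'/F$ be finite. If $G_{F'}$ acts by scalars on $\lambda/p\lambda$ for some lattice $\lambda$, then the mod $p$ cyclotomic character is a square, so $F'$ contains the quadratic subfield of $\Q(\zeta_p)$. For a given $F'$, this happens for at most $\log_2[F':\Q]$ primes. By \eqref{eq:inertia}, it also forces $p\ll[F':\Q]$.

Let $p$ be a Cartan prime, and let $x_p$ be a $G_F$-fixed Cartan structure on $T_pE$. Suppose that $\sigma\in\cG$ does not preserve $\{x_p,w_px_p\}$. Then $G_F\cap\sigma G_F\sigma^{-1}$ fixes a second vertex, or centralises a second copy of $\F_{p^2}$. A non-scalar element of $\F_{p^2}^\times$ can do neither, so this group acts by scalars on $E[p]$. Its fixed field has degree at most $d^2$. Thus a given $\sigma$ behaves in this way for at most $2\log_2d$ primes. If (i) fails at $p$, then at least half of the cosets $\sigma G_F$ behave in this way at $p$. So (i) fails for at most $4\log_2d$ Cartan primes.

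Let $p$ be a Borel prime. If $\delta_p\ne1$, take $x_p$ to be an orientation of the edge stabilised by $\cG$. Otherwise $\cG$ fixes a vertex. Since $G_F$ fixes at least two vertices, it fixes an edge $x_p$ leaving that vertex. If (i) fails, the orbit of $x_p$ has at least three elements. Then $x_p,\sigma x_p,\sigma'x_p$ are distinct for at least $2/9$ of the pairs of cosets $(\sigma G_F,\sigma'G_F)$. For such a pair, the intersection of the three corresponding conjugates of $G_F$ fixes three lines, so acts by scalars. Its fixed field has degree at most $d^3$, and we conclude as before.
\end{proof}

Now let $N$ be a product of distinct regular primes, all of Borel type or all of Cartan type. Let $X$ be $X_0(N)$ or $X_\ns(N)$ accordingly. For $\ell\nmid N$, let $x_\ell$ be a vertex fixed by $\cG$ or an end of an edge stabilised by $\cG$. For almost all $\ell$ we may and do take $x_\ell=[T_\ell E]$. Together with the $x_p$ of Definition~\ref{def:regular}, these define a point $x\in X(F)$, which we call a \emph{central point}. Its elliptic curve is isogenous to $E$ over $F$.

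For every prime $\ell$, let $\chi_\ell\colon\cG\to\{\pm1\}$ be the character through which $\cG$ permutes the orbit of $x_\ell$. When $\chi_\ell\ne1$, the two elements of this orbit are joined by a correspondence $Z_\ell$. This is $T_\ell$ if $\ell\nmid N$, and $w_\ell$ or $R_\ell$ if $\ell\mid N$. Let $\Omega=\cG/\bigcap_\ell\ker\chi_\ell$, an elementary abelian $2$-group of order at most $d$. For $\omega\in\Omega$ put
\[
Z_\omega=\prod_{\chi_\ell(\omega)=-1}Z_\ell,\qquad\varrho_\omega=Z_\omega/\deg Z_\omega\in\End(J_X)\otimes\Q,
\]
where $\deg$ is the degree over either factor.

\subsection{The height of the trace}

\begin{proposition}\label{prop:trace}
Let $x$ be a central point with $h=h(x)\ge N^C$. Let $D=[K(x):K]$, and let $z\in J_X(K)\otimes\R$ be the sum of the $K$-conjugates of $x$. Then for every real endomorphism $s$,
\[
\langle z,sz\rangle=\frac{Dh}n\Bigl(\sum_{\omega\in\Omega}\tr(s\varrho_\omega)+O(d\|s\|)\Bigr).
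\]
\end{proposition}

\begin{proof}
We sum $\langle x',sx''\rangle$ over the $D^2$ ordered pairs of conjugates. Each non-isogenous pair contributes $O(\|s\|h/n)$, by Theorem~\ref{thm:orthogonal}. For each $x'$, the conjugates $x''$ isogenous to $x'$ are indexed by $\omega\in\Omega$, and $(x',x'')$ lies on the modular correspondence $Z_\omega$. So it suffices to show that for such a pair
\begin{equation}\label{eq:pair}
\langle x',sx''\rangle=\frac hn\bigl(\tr(s\varrho_\omega)+O(\|s\|)\bigr).
\end{equation}

Suppose that $Z_\omega$ has total degree at least $n/1000$. Then the left side is $O(\|s\|h/n)$ by Theorem~\ref{thm:orthogonal}. Lemma~\ref{lem:rigid} and \eqref{eq:square} give $\|\varrho_\omega\|\ll1$, so \eqref{eq:pair} holds.

Otherwise, the normalisation of $Z_\omega$ is a modular curve of level at most $Nn$ and of degree $n\deg Z_\omega$ over the $j$-line. Let $\pi_1,\pi_2$ be its projections, and let $\tilde x$ be a point above $(x',x'')$. Then $\langle x',sx''\rangle=\langle\tilde x,\pi_1^*s\pi_{2*}\tilde x\rangle$. The endomorphism $\pi_1^*s\pi_{2*}$ has trace $\tr(sZ_\omega)$ and norm at most $n\|s\|$. So \eqref{eq:pair} follows from Corollary~\ref{cor:equi} with $\delta=n^{-2}$.
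\end{proof}

The main term will be bounded below by the following lemma.

\begin{lemma}\label{lem:positive}
Let $\Omega$ be a finite elementary abelian $2$-group. Let $(\chi_\ell)$ be a finite family of characters of $\Omega$, and let $\chi$ lie in the group they generate. If $\rho_\ell\in[-\frac{19}{20},\frac{19}{20}]$ for all $\ell$, then
\[
\sum_{\omega\in\Omega}\chi(\omega)\prod_{\chi_\ell(\omega)=-1}\rho_\ell\ge|\Omega|^{-5}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon_\ell\in\{0,1\}$ be independent random variables, with $\epsilon_\ell=1$ with probability $(1-\rho_\ell)/2$. The sum is $|\Omega|$ times the probability that $\prod\chi_\ell^{\epsilon_\ell}=\chi$. Choose a basis among the $\chi_\ell$, and condition on the variables outside it. Each remaining variable takes each value with probability at least $1/40$. So the probability is at least $40^{-\log_2|\Omega|}\ge|\Omega|^{-6}$.
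\end{proof}

Note that the eigenvalues of $T_\ell/(\ell+1)$ have absolute value at most $2\sqrt2/3<19/20$.

\section{Cartan curves}\label{sec:cartan}

In this section $N$ is a product of $k\ge2$ distinct primes, each at least $Ck$. Put $K=\Q(i)$ and $X=X_\ns(N)$. Let $E_0$ be the elliptic curve $y^2=x^3-x$, and identify $E_0[N]$ with $\Z[i]/N$. Then $T=(\Z[i]/N)^\times$ is a Cartan subgroup of $\GL_2(\Z/N)$. It is split at $p\equiv1$ and non-split at $p\equiv3\bmod4$. Let $Y=X_T$, and let $y_0\in Y(K)$ be the point defined by $E_0$. We have $n:=n_X=\prod p(p-1)$ and $n_Y=\prod p(p\pm1)$, so $n\le n_Y\le2n$.

The normalisers of the Cartan subgroups give actions of $G=(\Z/2)^k$ on $X$ and $Y$, defined over $\Q$. The group $G$ acts freely on the non-cuspidal non-CM points of $X$. It also acts freely on the orbit of $y_0$, since $\operatorname{Aut}(E_0)=\mu_4\subset T$.

\subsection{The generic part of the Jacobian}

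Call an irreducible representation of $\PGL_2(\F_p)$ \emph{generic} if it has dimension $p\pm1$ and is not isomorphic to its quadratic twist. At most five irreducible representations are not generic. A generic representation has no non-zero vector fixed by a Borel subgroup or by $\SL_2(\F_p)$. It has exactly one line fixed pointwise by each Cartan subgroup. The normaliser acts on this line by a sign, which is the same for split and non-split Cartan subgroups \cite{dSE}.

Let $\varepsilon\in\Q[\GL_2(\Z/N)]$ be the central idempotent of the representations which are generic at every $p\mid N$. By the facts above, $\varepsilon J_X$ and $\varepsilon J_Y$ are both isogenous to the product of the abelian varieties attached to one set of newforms $f$, each occurring once. We call these newforms \emph{generic}. They have weight $2$, level $N^2$ and trivial character. The group $G$ acts on $f$ by the same character $\psi_f$ on both curves. A generic $f$ does not have CM, because its CM field would ramify at some $p\mid N$, and the representation at $p$ would then equal its quadratic twist.

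Each generic $f$ gives a real self-adjoint idempotent $e_f$ of trace $1$ on either Jacobian. We write $|z|_f=|e_fz|$. It also gives a $G$-equivariant real homomorphism $u_f\colon J_X\to J_Y$ with $u_f'u_f=e_f$ and $u_fu_f'=e_f$. Homomorphisms with rational coefficients are dense in $\bigoplus_f\R u_f$.

The components of $y_0$ are Heegner points for $K$ and the trivial character. We use Kolyvagin's theorem in the form of \cite[Theorem~3.2]{Nek}; see also \cite{KL,YZZ}. It says that if such a point on the non-CM abelian variety $A_f$ is not torsion, then $A_f(K)$ has rank $\dim A_f$. In our notation:
\begin{equation}\label{eq:rankone}
\text{if $e_fy_0\ne0$, then $e_f(J_Y(K)\otimes\R)=\R\,e_fy_0$.}
\end{equation}

\subsection{The archimedean estimate}

\begin{proposition}\label{prop:RS}
For every generic $f$ we have $(\xi_Y\cdot\Theta_{e_f})_Y\ll\log N/n$.
\end{proposition}

\begin{proof}
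Let $\phi$ be the cusp form on $Y$ belonging to $f$. The function
\[
\Phi(\tau)=(\operatorname{Im}\tau)^2\sum_{\gamma\in\SL_2(\Z/N)}|(\phi|\gamma)(\tau)|^2
\]
is $\SL_2(\Z)$-invariant. By Lemma~\ref{lem:curvature}(b), we must show that $\int\Phi\log^+|j|\ll\log N\int\Phi$, where the integrals are over $\SL_2(\Z)\backslash\HH$.

Let $b(m)$ be the sum over $\gamma$ of the squared absolute values of the coefficients of $q^{m/N}$ in $\phi|\gamma$. If $m\mid N^\infty$ and $(m',N)=1$, then $b(mm')=b(m)a_{m'}(f)^2$. To see this, factor the Whittaker function of $\phi$. The primes not dividing $N$ contribute $a_{m'}(f)$. At the primes dividing $N$, the effect of $m'$ is to translate $\gamma$ by a diagonal element of $\GL_2(\Z/N)$. This does not change the sum: as $\phi$ is $T$-invariant and $\det T=(\Z/N)^\times$, the sum is proportional to the one over all of $\GL_2(\Z/N)$.

Unfolding against the Eisenstein series $E(\tau,s)$ of level $1$ now gives
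\[
I(s):=\int\Phi\,E(\cdot,s)=\Gamma(s+1)\Bigl(\frac N{4\pi}\Bigr)^{s+1}D(s)\,\frac{\zeta^{(N)}(s)L^{(N)}(s,\Sym^2f)}{\zeta^{(N)}(2s)} .
\]
Here the superscript removes the Euler factors at $N$, and $D(s)=\sum_{m\mid N^\infty}b(m)m^{-s-1}$ is non-increasing for real $s>1$. Since $f$ has no CM, $L(s,\Sym^2f)$ has no zero within $1/(C\log N)$ of $s=1$; see \cite{GHL} and \cite[Theorem~5.44]{IK}. By the Hadamard factorisation, its logarithmic derivative is $O(\log N)$ on $[1,2]$. Therefore the logarithmic derivative of $(s-1)I(s)$ is at most $C\log N$ on $(1,2]$.

The residue of $I(s)$ at $s=1$ is $\frac3\pi\int\Phi$. So for $s=1+1/\log N$ we have $I(s)\ll\log N\int\Phi$. On the fundamental domain, $\log^+|j(\tau)|\ll\operatorname{Im}\tau\ll E(\tau,s)$, and the result follows.
\end{proof}

\subsection{Local heights of the CM point}

\begin{proposition}\label{prop:anchor}
For every character $\psi$ of $G$,
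\[
\sum_{f\text{ generic},\ \psi_f=\psi}|y_0|_f^2\gg2^{-k}\log N .
\]
\end{proposition}

\begin{proof}
Let $\cM$ be the compactified moduli scheme over $\Z[i]$ of elliptic curves with a Drinfeld basis of the $N$-torsion. It is regular, finite over the $j$-line, and smooth away from $N$ \cite{KM}. Its geometric generic fibre is a disjoint union of copies of $X(N)$. We divide all arithmetic intersection numbers by $[K:\Q]$.

\emph{The divisor.} The geometric points with $j=1728$ form the set $\mu_4\backslash\GL_2(\Z/N)$. The group $G_K$ acts on the left through $T$, and $\GL_2(\Z/N)$ acts on the right. Let $c_0$ be the function on this set which equals $\psi$ on the normaliser of $T$ and vanishes elsewhere. Its $\ell^2$-norm satisfies $\|c_0\|^2=2^k|T|/4$. Let $c=\varepsilon c_0$, and let $D$ be the $K$-rational $\Q$-divisor with coefficients $c$.

The function $c_0$ is a tensor product over $p\mid N$. An irreducible representation of $\PGL_2(\F_p)$ has dimension at most $p+1$ and at most two independent Cartan-fixed vectors. So it carries a fraction $O(1/p)$ of the squared norm of the factor at $p$. Since every $p$ is at least $Ck$, we get
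\begin{equation}\label{eq:close}
\|c-c_0\|\le\|c_0\|/4 .
\end{equation}

The divisor $D$ has degree zero on each geometric component, because these degrees are $\SL_2(\Z/N)$-invariant functionals. For $p\mid N$, each component of the geometric fibre at $p$ is stable under a Borel subgroup of $\GL_2(\F_p)$ \cite[Theorem~13.7.6]{KM}. So the closure of $D$ is orthogonal to every vertical divisor.

The map $\cM_K\to Y_K$ has degree $|T|/2$, and it has ramification index $2$ above the points $gy_0$. Thus $D$ is half the pullback of $\varepsilon\sum_g\psi(g)gy_0$. The sum of the N\'eron--Tate heights of $D$ over the geometric components is therefore
\begin{equation}\label{eq:hD}
\hat h(D)=2^{k-1}\|c_0\|^2\sum_{\psi_f=\psi}|y_0|_f^2 .
\end{equation}

\emph{A Dirichlet form.} Let $Z_\alpha$ be the horizontal prime divisors above $j=1728$, and write $D=\sum c_\alpha Z_\alpha$. Each complex point of $Z_\alpha$ lies in its own component of the region $|j-1728|<2$. These components are all isometric to one fixed neighbourhood of $i\in\HH$. Give $Z_\alpha$ the Green function which equals $\frac12\log^+|j-1728|^{-1}$ on its own components and vanishes elsewhere. Then $2\sum Z_\alpha$ is the pullback of the point $1728$, with the Weil metric for the coordinate $j-1728$. So $Z_\alpha\cdot\sum_{\alpha'}Z_{\alpha'}=0$ for every $\alpha$, and
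\[
-D^2=\sum_{\{\alpha,\alpha'\}}(c_\alpha-c_{\alpha'})^2\,Z_\alpha\cdot Z_{\alpha'} .
\]
For $\alpha\ne\alpha'$, the number $Z_\alpha\cdot Z_{\alpha'}$ is a sum of non-negative terms at the finite places.

The curvature of $D$ is $\sum_Pc(P)\nu_P$, where $\nu_P$ is the probability measure on the circle $|j-1728|=1$ around $P$. Let $\vartheta$ be its potential, with hyperbolic mean zero on each component. The Sobolev trace inequality on the neighbourhoods above, and Selberg's bound $\lambda_1\ge3/16$ \cite{Sel}, give
\[
\int|\nabla\vartheta|^2\ll\Bigl|\sum_Pc(P)\int\vartheta\,d\nu_P\Bigr|\ll\|c\|\Bigl(\int|\nabla\vartheta|^2+|\vartheta|^2\Bigr)^{1/2}\ll\|c\|\Bigl(\int|\nabla\vartheta|^2\Bigr)^{1/2}.
\]
So passing to the flat metric changes $D^2$ by $O(\|c\|^2)$. By the Faltings--Hriljac formula,
\begin{equation}\label{eq:FH}
2\hat h(D)=\sum_{\{\alpha,\alpha'\}}(c_\alpha-c_{\alpha'})^2\,Z_\alpha\cdot Z_{\alpha'}+O(\|c_0\|^2).
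\end{equation}

\emph{The contribution of $p\mid N$.} Work over the strict henselisation at a prime above $p$, and sort the geometric points into residue classes. Each class splits into $r$ branches of equal degree $e$, namely the orbits of inertia.

If $p\equiv3\bmod4$, then $E_0$ is supersingular. A class is a coset of $\GL_2(\F_p)$, with $e\le p^2-1$ and $r\ge p(p-1)$. If $p\equiv1\bmod4$, then $E_0$ is ordinary. A class is a coset of the group of order $p(p-1)$ which acts trivially on the \'etale quotient of $E_0[p]$, with $e=p-1$ and $r=p$. In both cases $r/e\ge1/2$, and the support of $c_0$ fills at most a fraction $1/p$ of any class.

Let $\Pi$ be the operator which averages over residue classes. Since $\cM$ is regular, any two branches in the same class meet with multiplicity at least $1$. So the contribution of $p$ to the sum in \eqref{eq:FH} is at least the average, over the primes above $p$, of
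\[
\frac re\,\|c-\Pi c\|^2\log p .
\]
By Cauchy--Schwarz, $\|\Pi c_0\|^2\le\|c_0\|^2/p$. With \eqref{eq:close} this gives $\|c-\Pi c\|\ge\|c_0\|/2$. Summing over $p\mid N$, we get $2\hat h(D)\ge(\frac18\log N-O(1))\|c_0\|^2$. The result follows from \eqref{eq:hD}.
\end{proof}

\section{Applications to exceptional primes}\label{sec:applications}

\subsection{Height bounds}

We keep the notation of \S\ref{ss:central}.

\begin{theorem}\label{thm:cartan}
Suppose that $K=\Q(i)\subset F$. Let $N$ be a product of $k$ distinct regular Cartan primes, each at least $Ck$, and suppose that $2^k\ge Cd^{26}$. Then every central point $x\in X_\ns(N)(F)$ has $h(x)\le N^C$.
\end{theorem}

\begin{proof}
Suppose that $h=h(x)$ exceeds a large power of $N$. For $\omega\in\Omega$, let $g_\omega\in G$ be the product of the involutions $w_p$ occurring in $Z_\omega$. Let $\Psi$ be the group of characters of $G$ which are trivial on every $g_\omega$. Then $|\Psi|\ge2^k/d$. For generic $f$ with $\psi_f\in\Psi$, put
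\[
s_f=\frac{|y_0|_f^2}{|\Psi|\sum_{\psi_{f'}=\psi_f}|y_0|_{f'}^2},
\]
and put $s_f=0$ otherwise. Let $s=\sum s_fe_f$. Then $\tr s=1$ and $\|s\|^2\le1/|\Psi|$. By Proposition~\ref{prop:anchor},
\begin{equation}\label{eq:weights}
|y_0|_f^2\gg s_f\log N/d .
\end{equation}

If $s_f\ne0$, then $\varrho_\omega$ acts on $f$ by a product of numbers $a_\ell(f)/(\ell+1)$. So Lemma~\ref{lem:positive}, with $\chi=1$, gives $\sum_\omega\tr(s\varrho_\omega)\ge d^{-5}$. As $d\|s\|\le d^{3/2}2^{-k/2}$, Proposition~\ref{prop:trace} gives
\[
\sum_fs_f|z|_f^2\ge\frac{Dh}{2d^5n}.
\]
Corollary~\ref{cor:equi}, applied to each conjugate of $x$, gives $|z|_f\le D\sqrt{2h/n}$. Hence $\sum_fs_f|z|_f\gg d^{-5}\sqrt{h/n}$.

By \eqref{eq:rankone}, we have $\langle y_0,u_fz\rangle=\pm|y_0|_f|z|_f$. Let $t=\sum_f\pm\sqrt{s_f}\,u_f$, with the same signs. Since $y_0$ is $K$-rational, it has the same pairing with the image under $t$ of each conjugate of $x$. Using \eqref{eq:weights}, we find
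\[
\langle y_0,tx\rangle=\frac1D\sum_f\sqrt{s_f}\,|y_0|_f|z|_f\gg d^{-13/2}\sqrt{\frac{h\log N}n}.
\]
We have $tt'=\sum s_fe_f$. So $\|t\|=1$, and $(\xi_Y\cdot\Theta_{tt'})_Y\ll\log N/n$ by Proposition~\ref{prop:RS}. Replace $t$ by a close rational approximation in $\bigoplus\R u_f$ with $1\le\|t\|^2\le2$.

Since $t$ is $G$-equivariant, $\langle gy_0,tgx\rangle=\langle y_0,tx\rangle$ for all $g\in G$. Theorem~\ref{thm:TS} now applies to the $2^k$ pairs $(gy_0,gx)$, with $\Lambda\ll1$ and $\gamma\gg d^{-13}$. It gives $h\le N^C$.
\end{proof}

For Borel primes we use the winding quotient $J_e(p)$ of $J_0(p)$. It has finitely many rational points \cite{KL}, and $w_p$ acts on it as $-1$. It is non-zero for $p\ge17$ \cite{Mazur}, and its dimension is $\gg p^{1/9}$ for such $p$ \cite[Proposition~3]{Merel}.

\begin{theorem}\label{thm:borel}
Suppose that $K=\Q$. Let $N=p_1\cdots p_k$ be a product of distinct regular Borel primes, with $2^k\dim J_e(p_1)\ge Cd^{12}$. Then every central point $x\in X_0(N)(F)$ has $h(x)\le N^C$.
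\end{theorem}

\begin{proof}
Let $s$ be the orthogonal projector onto the part of $J_0(N)$ isogenous to $J_e(p_1)^{2^{k-1}}$. Then $sz=0$ and $\|s\|^2=\tr s=2^{k-1}\dim J_e(p_1)$.

For a newform $f$ in $J_e(p_1)$, the corresponding space of oldforms is a tensor product of two-dimensional spaces at $p_2,\dots,p_k$. So the trace of $\varrho_\omega$ on it is $2^{k-1}\prod_{\chi_\ell(\omega)=-1}\rho_\ell$, where:
\begin{itemize}
\item for $\ell\nmid N$, $\rho_\ell=a_\ell(f)/(\ell+1)$;
\item for $p=p_i$ with $i\ge2$, $\rho_p=0$ if $Z_p=w_p$, and $\rho_p=\frac12(1-1/p)$ if $Z_p=R_p$;
\item for $p=p_1$, $\rho_p=-1/p$ if $Z_p=R_p$, and $\rho_p=-1$ if $Z_p=w_p$.
\end{itemize}
In the very last case, the factor at $p_1$ is the character $\delta_{p_1}$. Every non-trivial $\delta_\ell$ equals $\chi_\ell$, so by Definition~\ref{def:regular}(ii) this character is a product of the other $\chi_\ell$. Thus Lemma~\ref{lem:positive} applies in every case, and $\sum_\omega\tr(s\varrho_\omega)\ge d^{-5}\tr s$.

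If $h(x)\ge N^C$, then Proposition~\ref{prop:trace} and $sz=0$ give $d^{-5}\tr s\ll d\sqrt{\tr s}$. This contradicts the hypothesis.
\end{proof}

\subsection{Counting primes}\label{ss:proofs}

We use a weak form of Le Fourn's explicit version \cite[Theorem~5.2]{LeFourn} of the theorem of Masser and W\"ustholz \cite{MW}. Let $E'$ be a non-CM elliptic curve over a field of degree $d$, and let $h$ be the maximum of $1$ and the height of $j(E')$. Let $S$ be a set of primes $p\ge7$ at which the Galois image lies in a Borel subgroup or in the normaliser of a Cartan subgroup. Then
\begin{equation}\label{eq:isogeny}
\prod_{p\in S}p\le(2dh)^C .
\end{equation}
The condition on $S$ is preserved by isogenies over the ground field and by field extensions.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may replace $F$ by $F(i)$. We count Borel primes and Cartan primes separately, taking $K=\Q$ for the former and $K=\Q(i)$ for the latter. Let $k$ be the least integer with $2^k\ge Cd^{26}$, so that $k\ll\log(2d)$. Let $S$ be the set of regular primes of the given type which are at least $Ck$. By Lemma~\ref{lem:regular}, it is enough to show that $|S|\ll k$.

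We may assume that $|S|\ge k$. Let $N$ be the product of the $k$ smallest primes in $S$. Then $N\ge2^k\ge2d$. By Theorem~\ref{thm:cartan} or~\ref{thm:borel}, $E$ is isogenous over $F$ to a curve whose $j$-invariant has height at most $N^C$. By \eqref{eq:isogeny},
\[
N^{|S|/k}\le\prod_{p\in S}p\le N^C ,
\]
so $|S|\le Ck$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We need only count exceptional primes $p>(2d)^C$. For these, \eqref{eq:inertia} rules out the projective images $A_4$, $S_4$ and $A_5$. By Dickson's classification, the image lies in a Borel subgroup or in the normaliser of a Cartan subgroup.

Consider first the Borel and split Cartan cases. Take $K=\Q$. Condition (ii) of Definition~\ref{def:regular} depends only on the isogeny class of $E$ over $\Qbar$, and we discard the at most $\log_2d$ primes where it fails. Let $p$ be the smallest remaining prime, if there is one. Over an extension of $F$ of degree at most $2$, it is a Borel prime, and it is regular by Lemma~\ref{lem:regular}. Theorem~\ref{thm:borel} applies with $N=p$. So over this extension $E$ is isogenous to a curve of height at most $p^C$. By \eqref{eq:isogeny}, there are $O(1)$ exceptional primes of size at least $p$.

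Now suppose that the image at $p$ lies in the normaliser of a non-split Cartan subgroup $T_p$. Let $\epsilon_p\colon G_F\to\{\pm1\}$ be the character whose kernel is the preimage of $T_p$. Elements of the normaliser outside $T_p$ have trace zero. We determine the ramification of $\epsilon_p$ at a finite place $v\nmid6$.

If $v\nmid p$, then inertia acts through a cyclic subgroup of $\SL_2(\F_p)$ of order $1,2,3,4$ or $6$. The order is $4$ exactly when the Kodaira type is $\mathrm{III}$ or $\mathrm{III}^*$. An element of $\SL_2(\F_p)$ of trace zero has order $4$. So $\epsilon_p$ can ramify only at places of these two types. If $p\equiv1\bmod4$, it does ramify at all of them, because $T_p\cap\SL_2(\F_p)$ has order $p+1\equiv2\bmod4$.

If $v\mid p$, then the image of inertia has order prime to $p$, so it is cyclic. By \eqref{eq:inertia}, it lies in $T_p$ and is not scalar. So $\epsilon_p$ is unramified at $v$, and inertia has no stable line in $E[p]$. If $p\equiv1\bmod4$, the type at $v$ is therefore not $\mathrm{III}$ or $\mathrm{III}^*$: otherwise $j\equiv1728$, and the reduction would be potentially ordinary.

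The quadratic characters unramified outside a finite set $\Sigma$ of places, containing those above $2$ and $\infty$, form a group of rank at most $|\Sigma|+r(F)$. So all the $\epsilon_p$ together generate a group of rank $\rho\le3d+m+r(F)$. For $p\equiv p'\equiv1\bmod4$, the product $\epsilon_p\epsilon_{p'}$ is unramified outside $6\infty$. So the $\epsilon_p$ with $p\equiv1\bmod4$ generate a group of rank $\rho\le3d+r(F)+1$.

In either case, pass to the extension of $F$ of degree $2^\rho$ cut out by the group. Over it, $E[p]$ is absolutely reducible for each of the primes in question. By Theorem~\ref{thm:A}, there are $O(\rho+\log(2d))$ of them.
\end{proof}

\begin{remark}\label{rem:limit}
When $p\equiv3\bmod4$, elements of order $4$ in $\SL_2(\F_p)$ occur both in $T_p$ and in its non-trivial coset. So the characters $\epsilon_p$ could be independent. In that case the field degree doubles with each new prime, which cancels the gain from the automorphism $w_p$. This is why $m$ appears in Theorem~\ref{thm:B}.
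\end{remark}

\begin{thebibliography}{BDMTV19}

\bibitem[Abr96]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20.

\bibitem[BDHS24]{BDHS} L. A. Betts, J. Duque-Rosero, S. Hashimoto and P. Spelier, \emph{Local heights on hyperelliptic curves and quadratic Chabauty}, arXiv:2401.05228.

\bibitem[BDMTV19]{BDMTV} J. S. Balakrishnan, N. Dogra, J. S. M\"uller, J. Tuitman and J. Vonk, \emph{Explicit Chabauty--Kim for the split Cartan modular curve of level 13}, Ann. of Math. 189 (2019).

\bibitem[BMV26]{BMV} J. S. Balakrishnan, J. S. M\"uller and J. Vonk, \emph{Local heights on non-split Cartan modular curves}, arXiv:2612.35425.

\bibitem[Bom82]{Bom82} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982).

\bibitem[Bom93]{Bom93} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa 20 (1993).

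\bibitem[BP11]{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).

\bibitem[CU03]{CU} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003).

\bibitem[DLF21]{DLF} N. Dogra and S. Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. 380 (2021).

\bibitem[DLM22]{DLM} V. Dose, G. Lido and P. Mercuri, \emph{Automorphisms of Cartan modular curves of prime and composite level}, Algebra Number Theory 16 (2022).

\bibitem[dSE00]{dSE} B. de Smit and B. Edixhoven, \emph{Sur un r\'esultat d'Imin Chen}, Math. Res. Lett. 7 (2000).

\bibitem[Elk04]{Elkies} N. D. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. 224, Birkh\"auser, 2004.

\bibitem[GFP25]{GFP} N. Garcia-Fritz and H. Pasten, \emph{Effective Mordell for curves with enough automorphisms}, arXiv:2503.10443.

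\bibitem[GHL94]{GHL} D. Goldfeld, J. Hoffstein and D. Lieman, \emph{An effective zero-free region}, appendix to a paper of J. Hoffstein and P. Lockhart, Ann. of Math. 140 (1994).

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[KL90]{KL} V. A. Kolyvagin and D. Yu. Logach\"ev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).

\bibitem[KM85]{KM} N. M. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton Univ. Press, 1985.

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LF16]{LeFourn} S. Le Fourn, \emph{Surjectivity of Galois representations associated with quadratic $\Q$-curves}, Math. Ann. 365 (2016).

\bibitem[Maz77]{Mazur} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

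\bibitem[Mer96]{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).

\bibitem[MU98]{MU} P. Michel and E. Ullmo, \emph{Points de petite hauteur sur les courbes modulaires $X_0(N)$}, Invent. Math. 131 (1998).

\bibitem[MW93]{MW} D. W. Masser and G. W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. 25 (1993).

\bibitem[Nek07]{Nek} J. Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, Cambridge Univ. Press, 2007.

\bibitem[Par18]{Parent} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory 12 (2018).

\bibitem[Sel65]{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem[Ser72]{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

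\bibitem[Tur26]{Turcas} \c{T}urca\c{s}, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem[Voj89]{Vojta89} P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. 98 (1989).

\bibitem[Voj91]{Vojta91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem[Yua08]{Yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[YZZ13]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Princeton Univ. Press, 2013.

\bibitem[Zha95]{Zhang} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
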